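\documentclass[reqno, 12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\begin{document}
\title{A uniform bound for orthogonal exponentials on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of mutually orthogonal exponentials on a disk is bounded by an absolute constant. Such families are finite by a theorem of Fuglede, but earlier bounds on their size grow with the distances between the frequencies. For the ball in $\R^d$ we obtain the bound $d^{Cd}$, which improves to $d^{C\log d}$ if the frequencies are at least $Cd^{16}$ apart. The proof combines an expansion of the Bessel phase, jointly in order and argument, with rank and integrality arguments at different scales. It also applies to ellipsoids, to weighted balls, and to spheres of dimension at least three.
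\end{abstract}
\maketitle

\section{Introduction}

Let $\mathbb B^d$ be the unit ball in $\R^d$, $d\geq 2$. A set $\Lambda\subseteq\R^d$ is called \emph{orthogonal} if the functions $e^{2\pi i\lambda\cdot x}$, $\lambda\in\Lambda$, are mutually orthogonal in $L^2(\mathbb B^d)$. The study of these sets goes back to Fuglede's 1974 paper on spectral sets \cite{fug74}. Iosevich, Katz, and Pedersen \cite{ikp} showed that they never give a basis, and Fuglede \cite{fug01} proved that they are always finite. Iosevich and Rudnev \cite{ir} extended the finiteness theorem to smooth symmetric convex bodies of positive curvature in dimensions $d\not\equiv 1\pmod 4$.

These results leave open whether the size of an orthogonal set is bounded independently of the set, even for the disk. That question is stated by Iosevich and Kolountzakis \cite{ik}. For $d=2$ they proved that $\#\Lambda=O(t)$ if two points of $\Lambda$ are at distance $t$, and deduced that $\Lambda$ has $O(R^{2/3})$ points in any disk of radius $R$. Zakharov \cite{zak} improved this to $O_\epsilon(R^{3/5+\epsilon})$, which is the best earlier bound that we know of.

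The purpose of this paper is to answer the question affirmatively. We go beyond the results above in two respects:
\begin{itemize}
\item Our bound does not depend on the diameter of $\Lambda$, or on any other distance in it.
\item It holds in every dimension, with explicit dependence on the dimension.
\end{itemize}
Throughout, $C$ and all constants implied by $O(\cdot)$ are absolute and effective.

\begin{theorem}\label{thm:main} For every $d\geq 2$, an orthogonal set for $\mathbb B^d$ has at most $d^{Cd}$ elements. In particular, the size of an orthogonal set for the disk is bounded by an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:sep} An orthogonal set for $\mathbb B^d$ whose points are at mutual distance at least $Cd^{16}$ has at most $d^{C\log d}$ elements.
\end{theorem}

\noindent We do not determine the maximal size. In the plane we know of no example with more than three points, and our constant is far larger than three.

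Both theorems are cases of a statement about zeros of the Bessel functions $J_\nu$.

\begin{theorem}\label{thm:zeros} Let $2\leq p\leq d$ be integers, and let $Z\subseteq\R^d$ satisfy $J_{p/2}(|x-y|)=0$ for all distinct $x,y\in Z$. Then $\#Z\leq d^{Cd}$. If all these distances are at least $Cd^{16}$, then $\#Z\leq d^{C\log d}$.
\end{theorem}

We work with the modulus and the phase,
\[J_\nu(z)=M_\nu(z)\cos\theta_\nu(z),\qquad Y_\nu(z)=M_\nu(z)\sin\theta_\nu(z),\]
and, to track the dimension, we follow Sher \cite{sher} in expanding them as functions of both $\nu$ and $z$. The modulus is given by Nicholson's formula \cite[\S13.73]{watson},
\begin{equation}\label{eq:nicholson}
M_\nu^2(z)=\frac{8}{\pi^2}\int_0^\infty K_0(2z\sinh t)\cosh(2\nu t)\,dt,
\end{equation}
and the phase is then determined by \cite[10.18.8, 10.18.18]{dlmf}
\begin{equation}\label{eq:phase}
\theta_\nu'(z)=\frac{2}{\pi zM_\nu^2(z)},\qquad \lim_{z\to\infty}\big(\theta_\nu(z)-z\big)=-\Big(\frac\nu2+\frac14\Big)\pi.
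\end{equation}
After a rescaling, the phase attaches to each large distance $r$ in $Z$ an \emph{integer} $n$ with
\begin{equation}\label{eq:intro}
n^2=r^2+\gamma+\kappa r^{-2}+O(d^6r^{-4}),\qquad \gamma>0,\quad\kappa\neq 0.
\end{equation}
For fixed order this is a form of McMahon's classical expansion. The uniformity of the remainder in the order is what lets us follow the dimension.

Each term of \eqref{eq:intro} has its own role. The matrix of the numbers $r^2$ has low rank, so the integer matrix of the numbers $n^2$ has many eigenvalues near $-\gamma$. Since $\kappa\neq0$, these eigenvalues cannot almost all equal one rational number. This leads to a contradiction if there are many points whose distances are bounded by a fixed power of one another. In the opposite regime, where the distances grow very rapidly, the contradiction comes from the sign of $\gamma$.

Several ingredients have precedents. Larman, Rogers, and Seidel \cite{lrs} used the low rank of a distance matrix to produce a multiple eigenvalue of an integer matrix. Showing that an integer determinant is too small to be nonzero is the method of Bombieri and Pila \cite{bp}, and related techniques were applied to integer distance sets by Greenfeld, Iliopoulou, and Peluse \cite{gip}. Bounding ranks through entrywise products is a standard device, see for example \cite{alon}. Finally, the fact that differences of distances to a far point are nearly integers underlies the earlier work on orthogonal sets, and descends from the theorem of Anning and Erd\H os \cite{ae}.

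The paper is organized as follows. In section 2 we deduce Theorems \ref{thm:main} and \ref{thm:sep} from Theorem \ref{thm:zeros}, and give further applications and examples. Sections 3--6 contain the proof of Theorem \ref{thm:zeros}. We establish \eqref{eq:intro} in section 3, treat comparable distances in section 4 and widely different distances in section 5, and combine the two regimes in section 6. An appendix collects the linear algebra that we use.

\section{Applications and Examples}

\subsection{Balls and ellipsoids}
The Fourier transform of the indicator function of $\mathbb B^d$ is $|\xi|^{-d/2}J_{d/2}(2\pi|\xi|)$. So $\Lambda$ is orthogonal exactly when $Z=2\pi\Lambda$ satisfies the hypothesis of Theorem \ref{thm:zeros} with $p=d$. This gives Theorems \ref{thm:main} and \ref{thm:sep}. An affine map of the domain acts linearly on its orthogonal sets, so Theorem \ref{thm:main} holds for every ellipsoid as well.

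\subsection{Other radial measures}
Up to constant factors, the Fourier transform of $(1-|x|^2)_+^\alpha$, $\alpha>-1$, is $|\xi|^{-\nu}J_\nu(2\pi|\xi|)$ with $\nu=d/2+\alpha$. That of surface measure on the unit sphere has the same form with $\nu=d/2-1$. If $2\nu>d$, we may regard $\R^d$ as a subspace of $\R^{2\nu}$. Theorem \ref{thm:zeros} therefore yields:

\begin{corollary} The number of mutually orthogonal exponentials is at most $d^{Cd}$ for surface measure on the unit sphere in $\R^d$, $d\geq4$. It is at most $p^{Cp}$ for the weight $(1-|x|^2)_+^{\alpha}$ on $\R^d$, $d\geq2$, where $2\alpha$ is a non-negative integer and $p=d+2\alpha$.
\end{corollary}

\subsection{Examples}

\begin{example} A regular simplex whose edge length is a zero of $J_{d/2}(2\pi\,\cdot\,)$ is an orthogonal set with $d+1$ points. The edge may be arbitrarily long, so the bound in Theorem \ref{thm:sep} cannot be replaced by anything smaller than $d+1$.
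\end{example}

\begin{example} Theorem \ref{thm:zeros} fails for $p=1$. The positive zeros of $J_{1/2}$ are the multiples of $\pi$, so $Z$ may be an infinite arithmetic progression. In particular the sphere in $\R^3$ carries infinitely many orthogonal exponentials. When $d\equiv1\pmod 4$ the zeros of $J_{d/2}$ also approach $\pi\Z$, so the leading term of the phase is not enough to prove Theorem \ref{thm:main}.
\end{example}

\section{Asymptotics of the Bessel phase}

In the terminology of \cite{sher}, the expansion we need lives at the corner where the faces ae and abe meet. We derive it directly from \eqref{eq:nicholson}, in order to have an explicit remainder. Write
\[p=2\nu,\qquad w_\nu(z):=\theta_\nu(z)+\Big(\frac\nu2+\frac14\Big)\pi.\]

\begin{theorem}\label{thm:phase} For $p\geq 2$ and $z\geq Cp$, we have $w_\nu(z)>0$ and
\[w_\nu(z)^2=z^2+\frac{p^2-1}{4}+\frac{(p^2-1)(p^2-7)}{48z^2}+O\Big(\frac{p^6}{z^4}\Big).\]
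\end{theorem}

\begin{proof} The substitution $\tau=z\sinh t$ in \eqref{eq:nicholson} gives
\[\frac{\pi z}{2}M_\nu^2(z)=\frac4\pi\int_0^\infty K_0(2\tau)\,\Phi(\tau/z)\,d\tau,\qquad \Phi(y):=\frac{\cosh(p\arsinh y)}{\sqrt{1+y^2}}.\]
Every derivative of $\arsinh y$ of positive order is bounded on $\R$, and $\arsinh y\leq y$ for $y\geq0$. Hence $\Phi^{(6)}(y)=O(p^6e^{py})$ for $y\geq0$. Since $\Phi$ is even, Taylor's theorem gives
\[\Phi(y)=1+\frac{p^2-1}{2}y^2+\frac{(p^2-1)(p^2-9)}{24}y^4+O(p^6y^6e^{py}).\]
For $z\geq p$ and $y=\tau/z$ we have $e^{py}\leq e^\tau$, and $K_0(2\tau)\tau^6e^\tau$ is integrable. By \cite[10.43.19]{dlmf}, the moments $\frac4\pi\int_0^\infty K_0(2\tau)\tau^{2k}\,d\tau$ equal $1$, $\frac14$, $\frac9{16}$ for $k=0,1,2$. Therefore
\[\frac{\pi z}{2}M_\nu^2(z)=1+\frac{p^2-1}{8z^2}+\frac{3(p^2-1)(p^2-9)}{128z^4}+O\Big(\frac{p^6}{z^6}\Big).\]
For $z\geq Cp$ we may take reciprocals. By \eqref{eq:phase},
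\[w_\nu'(z)=1-\frac{p^2-1}{8z^2}-\frac{(p^2-1)(p^2-25)}{128z^4}+O\Big(\frac{p^6}{z^6}\Big),\]
and $w_\nu(z)-z\to0$ as $z\to\infty$. Integrating from infinity, we obtain
\[w_\nu(z)=z+\frac{p^2-1}{8z}+\frac{(p^2-1)(p^2-25)}{384z^3}+O\Big(\frac{p^6}{z^5}\Big).\]
This is positive, and squaring it proves the theorem.
\end{proof}

For the rest of the paper we fix integers $2\leq p\leq d$ and set
\[T:=C_0d^{16},\qquad L:=50d^2,\]
where $C_0$ is an absolute constant, large enough for the finitely many inequalities below in which $T$ is used.

\begin{definition} A number $r$ is \emph{admissible} if $r\geq T$ and $J_{p/2}(\pi r/4)=0$. A subset of $\R^d$ is \emph{admissible} if every distance between two distinct points of it is admissible.
\end{definition}

For admissible $r$ put $n(r):=\frac4\pi w_\nu(\pi r/4)$. The modulus never vanishes, so at a zero of $J_\nu$ the phase lies in $\pi\Z-\frac\pi2$. Thus $n(r)\in4\Z+p-1$, and $n(r)$ is a positive integer. Define
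\[\gamma:=\frac{4(p^2-1)}{\pi^2},\qquad \kappa:=\frac{16(p^2-1)(p^2-7)}{3\pi^4}.\]
Since $p\geq 2$ is an integer,
\begin{equation}\label{eq:constants}
1.2\leq\gamma\leq d^2/2,\qquad 0.4\leq|\kappa|\leq d^4.
\end{equation}

\begin{corollary} For every admissible $r$, the integer $n(r)$ satisfies
\begin{gather}
n(r)^2=r^2+\gamma+\kappa r^{-2}+O(d^6r^{-4}),\label{eq:three}\\
n(r)=r+\frac{\gamma}{2r}+O(d^4r^{-3}),\label{eq:two}\\
\frac1{3r}\leq n(r)-r\leq\frac{d^2}{r}.\label{eq:one}
\end{gather}
\end{corollary}
\begin{proof} The first statement is Theorem \ref{thm:phase} with $z=\pi r/4$, and the second follows by taking a square root. By \eqref{eq:constants} and \eqref{eq:three} we have $1\leq n(r)^2-r^2\leq d^2$, so $2r\leq n(r)+r\leq3r$. Dividing gives the third.
\end{proof}

\section{Points at comparable distances}

Let
\[E:=40L,\qquad N_1:=(d+2)^2(4E+6),\]
and note that $N_1=O(d^4)$. The goal of this section is the following bound.

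\begin{proposition}\label{prop:comparable} Let $t\geq T$, and let $Y$ be an admissible set all of whose distances lie in $[t,t^E]$. Then $\#Y\leq N_1$.
\end{proposition}

\begin{proof} Suppose not. Passing to a subset, we may assume that $\#Y=k:=N_1+1$. We use real symmetric matrices indexed by $Y$. Let $I$ be the identity and $U$ the matrix with all entries $1$. Let $D$, $Q$, and $F$ have zero diagonal and off-diagonal entries
\[D_{xy}=|x-y|^2,\qquad Q_{xy}=n(|x-y|)^2,\qquad F_{xy}=Q_{xy}-D_{xy}-\gamma.\]
Then $Q=D+\gamma(U-I)+F$. Since $|x-y|^2=|x|^2+|y|^2-2x\cdot y$, both $D$ and $D+\gamma U$ have rank at most $d+2$.

By Dirichlet's theorem there are integers $a,b$ with $1\leq b\leq t$ and $|a-b\gamma|\leq1/t$. Consider the \emph{integer} matrix
\begin{equation}\label{eq:split}
A:=bQ+aI=b(D+\gamma U)+S,\qquad S:=bF+(a-b\gamma)I.
\end{equation}
We show that $S$ has small norm but large rank.

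By \eqref{eq:three} the entries of $F$ are $O(d^4t^{-2})$. As $k=O(d^4)$ and $t\geq C_0d^{16}$, the operator norms satisfy
\begin{equation}\label{eq:norms}
\|S\|=O(d^8t^{-1})\leq t^{-1/2},\qquad \|A\|\leq4kt^{2E+1}+d^2t\leq t^{2E+2}.
\end{equation}

For the rank we use the entrywise product with $D$. Since $D$ has zero diagonal, $S\circ D=b\,F\circ D$. By \eqref{eq:three},
\[\|F\circ D-\kappa(U-I)\|=O(kd^6t^{-2})<0.4\leq|\kappa|.\]
The eigenvalues of $U-I$ are $k-1$ and $-1$, so $F\circ D$ is invertible. Lemma \ref{lem:hadamard} now gives $k\leq(d+2)\rank S$. Writing $\rho=\rank A$, we conclude from \eqref{eq:split} that
\begin{equation}\label{eq:rank}
\rho\geq\frac{k}{d+2}-(d+2)>(d+2)(4E+5).
\end{equation}

By Lemma \ref{lem:eigen} and \eqref{eq:norms}, all but at most $d+2$ eigenvalues of $A$ have absolute value at most $t^{-1/2}$. So the product of the nonzero eigenvalues has absolute value at most
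\[t^{(2E+2)(d+2)}\,t^{-(\rho-d-2)/2},\]
which is less than $1$ by \eqref{eq:rank}. But by the same lemma this product is a nonzero integer. This contradiction completes the proof.
\end{proof}

\section{Points at widely different distances}

We now turn to the opposite regime. We first rule out long sequences of rapidly receding points, and then describe how two distant clusters must be positioned.

\subsection{Chains}

\begin{definition} A \emph{chain of length $k$} is a sequence of distinct points $x_0,\dots,x_k$, forming an admissible set, such that the distances $R_j:=|x_j-x_0|$ satisfy $R_{j+1}\geq R_j^L$ for $1\leq j<k$.
\end{definition}

\begin{proposition}\label{prop:chain} Every chain has length at most $2d^3$.
\end{proposition}

The idea is that the directions from $x_0$ to the later points are close to vectors of a lattice determined by the earlier points. These lattice vectors satisfy an integer relation with comparatively small coefficients, which turns out to be incompatible with \eqref{eq:one}.

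\begin{proof} Suppose that $k>2d^3$. Translate so that $x_0=0$, and let $\omega_j=x_j/R_j$. For $1\leq i<j$ we have the elementary bounds
\[0\leq|x_j-x_i|-(R_j-\omega_j\cdot x_i)\leq R_i^2/R_j.\]
By \eqref{eq:one}, $R_j$ is within $d^2/R_j$ of an integer and $|x_j-x_i|$ is within $2d^2/R_j$ of an integer. Hence there are integers $m_{ij}$ with
\begin{equation}\label{eq:mij}
|\omega_j\cdot x_i-m_{ij}|\leq2R_i^2/R_j,\qquad |m_{ij}|\leq2R_i.
\end{equation}

We begin by locating a long stretch of the chain that stays near a fixed subspace. Going through $j=1,2,\dots,k$ in order, call $j$ \emph{fresh} if $x_j$ is at distance at least $1$ from the span of the earlier $x_h$ with $h$ fresh. The index $1$ is fresh, and there are at most $d$ fresh indices. Let $\ell=\binom{d+2}{2}\leq\frac32d^2$. Since $k>2d^3\geq d(\ell+1)$, there is a block $\mathcal B$ of $\ell+1$ consecutive indices, none of them fresh.

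Let $\mathcal F$ be the set of fresh indices preceding $\mathcal B$, and let $V$ be the span of the $x_h$, $h\in\mathcal F$. Put
\[H:=\max_{h\in\mathcal F}R_h,\qquad G:=H^{5d^2}.\]
For $j\in\mathcal B$ we then have $R_j\geq H^L=G^{10}$ and $\dist(\omega_j,V)<1/R_j$.

Next we replace the directions by lattice vectors. For $j\in\mathcal B$, let $\eta_j$ be the unique vector in $V$ with
\[\eta_j\cdot x_h=m_{hj}\qquad(h\in\mathcal F).\]
Apply Lemma \ref{lem:basis} to the difference between $\eta_j$ and the orthogonal projection of $\omega_j$ to $V$. Using \eqref{eq:mij}, we get
\begin{equation}\label{eq:eta}
|\eta_j-\omega_j|\leq\frac{2\sqrt d\,H^{2d}+1}{R_j}\leq\frac{G}{R_j}.
\end{equation}
Together with \eqref{eq:mij} this shows that, for $i<j$ in $\mathcal B$,
\begin{equation}\label{eq:etafacts}
\big||\eta_j|^2-1\big|\leq\frac{3G}{R_j},\qquad |\eta_j\cdot x_i-m_{ij}|\leq\frac{3R_i^2}{R_j}.
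\end{equation}

For each $j\in\mathcal B$, list the values of all monomials of degree at most two in the integers $m_{hj}$, $h\in\mathcal F$. This gives $\ell+1$ integer vectors, each with at most $\ell$ entries, all bounded by $4H^2$. By Lemma \ref{lem:cramer} they satisfy a nontrivial relation with integer coefficients $c_j$, where
\[|c_j|\leq\ell!\,(4H^2)^\ell\leq H^{3\ell}\leq G,\qquad \sum_{j\in\mathcal B}|c_j|\leq G^2.\]
The vector $\eta_j$ is a fixed linear function of $(m_{hj})_{h\in\mathcal F}$, and $|\eta_j|^2$ is a fixed quadratic function of it. Therefore
\begin{equation}\label{eq:relation}
\sum_{j\in\mathcal B}c_j=0,\qquad\sum_{j\in\mathcal B}c_j\eta_j=0,\qquad\sum_{j\in\mathcal B}c_j|\eta_j|^2=0.
\end{equation}
Let $i$ be the smallest index with $c_i\neq0$. We may assume that $c_i\geq1$, and by the first equation $i$ is not the last index of $\mathcal B$. Solving \eqref{eq:relation} for the terms with $j=i$ and using \eqref{eq:etafacts}, we find
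\begin{equation}\label{eq:improved}
c_i\big||\eta_i|^2-1\big|\leq\frac{3G^3}{R_{i+1}},\qquad \dist(c_i\,\eta_i\cdot x_i,\Z)\leq\frac{3G^2R_i^2}{R_{i+1}}.
\end{equation}
The point is that these errors are governed by $R_{i+1}$ rather than $R_i$.

Finally, consider the number
\[\xi:=c_i\Big(n(R_i)-R_i+\frac{R_i}{2}|\eta_i-\omega_i|^2\Big).\]
Expanding the square and using $x_i=R_i\omega_i$ gives
\[\xi=c_i\,n(R_i)-c_i\,\eta_i\cdot x_i+\frac{R_i}{2}\,c_i\big(|\eta_i|^2-1\big).\]
So by \eqref{eq:improved}, $\dist(\xi,\Z)\leq5R_i^3/R_{i+1}\leq R_i^{-2}$. On the other hand, \eqref{eq:one} and \eqref{eq:eta} show that
\[\frac{1}{3R_i}\leq\xi\leq\frac{G(d^2+G^2/2)}{R_i}<\frac12.\]
These two statements are contradictory, which proves the proposition.
\end{proof}

\subsection{Pairs of clusters}

\begin{definition} Two nonempty sets $Y',Y''\subseteq\R^d$ are \emph{remote at scale $s$} if $s\geq T$, both sets have diameter at most $s$, and $\dist(Y',Y'')\geq s^{10}$.
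\end{definition}

Remote subsets of an admissible set are nearly perpendicular, apart from the direction joining them. Here is the precise statement.

\begin{proposition}\label{prop:clusters} Let $Y',Y''$ be subsets of an admissible set which are remote at scale $s$. Fix $y'\in Y'$ and $y''\in Y''$, write $y''-y'=R\omega$ with $R>0$ and $|\omega|=1$, and let $\Pi$ be the orthogonal projection onto $\omega^\perp$. Then:
\begin{enumerate}
\item $|\Pi u'\cdot\Pi u''|\leq s^{-6}$ for all $u'\in\conv(Y'-Y')$ and $u''\in\conv(Y''-Y'')$;
\item $|\Pi v|\geq1$ for every nonzero $v\in Y'-y'$.
\end{enumerate}
\end{proposition}

\begin{proof} For $v'\in Y'-y'$ and $v''\in Y''-y''$, consider the integer $f(v',v''):=n(|R\omega+v''-v'|)$. Taylor's theorem and \eqref{eq:two} give
\begin{equation}\label{eq:f}
f(v',v'')=R+\omega\cdot(v''-v')+\frac{|\Pi(v''-v')|^2+\gamma}{2R}+O\Big(\frac{s^3}{R^2}\Big).
\end{equation}
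Hence
\[f(v',v'')-f(v',0)-f(0,v'')+f(0,0)=-\frac{\Pi v'\cdot\Pi v''}{R}+O\Big(\frac{s^3}{R^2}\Big).\]
The left side is an integer and the right side has absolute value less than $1$, so both vanish. Thus $\Pi v'\cdot\Pi v''=O(s^3/R)=O(s^{-7})$, and (1) follows by bilinearity.

For (2), comparing $f(v,0)$ with $f(0,0)$ in \eqref{eq:f} shows that $\omega\cdot v$ is within $O(s^2/R)\leq s^{-7}$ of an integer $m$. By the lower bound in \eqref{eq:one},
\[|m|\leq|v|+s^{-7}<n(|v|),\]
so $|m|\leq n(|v|)-1$. The upper bound in \eqref{eq:one} then gives $|\omega\cdot v|\leq|v|-\frac12$. Therefore $|\Pi v|^2=|v|^2-(\omega\cdot v)^2\geq|v|/2\geq1$.
\end{proof}

\section{Combinatorics of scales}

In this section we combine the two regimes and prove Theorem \ref{thm:zeros}. The first step is to find two large remote clusters in any large admissible set. Let
\[k_0:=2d^3+1,\qquad N_2:=2k_0N_1,\]
so that $N_2=O(d^7)$.

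\begin{lemma}\label{lem:splitting} A finite admissible set $Y$ with $\#Y\geq N_2$ has two subsets which are remote at some scale, each containing at least $\#Y/N_2$ points.
\end{lemma}

\begin{proof} Suppose that it does not. We construct sets $Y=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_{k_0}$, with diameters $\Delta_i$, such that
\begin{equation}\label{eq:nested}
\#Y_i\geq\Big(1-\frac{i}{2k_0}\Big)\#Y,\qquad \Delta_{i+1}^{2L}\leq\Delta_i.
\end{equation}

Assume that $Y_i$ has been constructed, with $i<k_0$, and put $t=\Delta_i^{1/E}$. We have $\#Y_i\geq N_2/2>N_1$. So $t>T$, since otherwise all distances in $Y_i$ would lie in $[T,T^E]$, contrary to Proposition \ref{prop:comparable}. By the same proposition, a maximal $t$-separated subset of $Y_i$ has at most $N_1$ points. We may therefore partition $Y_i$ into at most $N_1$ pieces of diameter at most $s:=2t$.

The largest piece $Y'$ has at least $\#Y/(2N_1)\geq\#Y/N_2$ points. By our assumption, every piece at distance at least $s^{10}$ from $Y'$ has fewer than $\#Y/N_2$ points. Remove all such pieces, and call what remains $Y_{i+1}$. At most $N_1\#Y/N_2=\#Y/(2k_0)$ points have been removed, and
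\[\Delta_{i+1}\leq2s^{10}+3s\leq t^{20}=\Delta_i^{1/(2L)}.\]
This gives \eqref{eq:nested}.

Now choose $x_0\in Y_{k_0}$. For $1\leq j\leq k_0$, choose $x_j\in Y_{k_0-j}$ with $|x_j-x_0|\geq\frac12\Delta_{k_0-j}$. Each $Y_i$ has at least two points, so $\Delta_i\geq T$, and for $1\leq j<k_0$ we get
\[|x_{j+1}-x_0|\geq\tfrac12\Delta_{k_0-j}^{2L}\geq\Delta_{k_0-j}^L\geq|x_j-x_0|^L.\]
So $x_0,\dots,x_{k_0}$ is a chain of length $k_0>2d^3$, contradicting Proposition \ref{prop:chain}.
\end{proof}

Each application of Lemma \ref{lem:splitting} roughly doubles the dimension that the set must occupy. In the next statement, all balls are closed and centered at the origin.

\begin{proposition}\label{prop:doubling} Let $0\leq h\leq\lceil\log_2d\rceil$ be an integer, and let $Y$ be a finite admissible set with $\#Y\geq2N_2^{h+1}$. Then $\conv(Y-Y)$ contains the ball of radius $3^{-h-1}$ in some subspace of dimension $2^h+1$.
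\end{proposition}

\begin{proof} We use induction on $h$. Let $Y',Y''$ be given by Lemma \ref{lem:splitting}, so that each has at least $2N_2^h$ points. We keep the notation of Proposition \ref{prop:clusters}. The set $\mathcal C:=\conv(Y-Y)$ is convex and symmetric, and it contains $R\omega$.

Suppose that $h=0$, and choose a nonzero $v\in Y'-y'$. Both $v$ and $-(\omega\cdot v)\omega$ lie in $\mathcal C$, and hence so does their midpoint $\frac12\Pi v$. By Proposition \ref{prop:clusters}(2), $\mathcal C$ thus contains two orthogonal vectors of length $\frac12$ and their negatives. So it contains a disk of radius $\frac13$.

Now suppose that $h\geq1$. By the inductive hypothesis, $\conv(Y'-Y')$ and $\conv(Y''-Y'')$ contain balls of radius $3^{-h}$ in subspaces of dimension $2^{h-1}+1$. Intersect these subspaces with $\omega^\perp$ to obtain subspaces $W',W''$ of dimension at least $2^{h-1}$. Since $3^h\leq3d^2\leq s$, Proposition \ref{prop:clusters}(1) gives
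\[|u'\cdot u''|\leq9^hs^{-6}|u'||u''|\leq\tfrac12|u'||u''|\qquad(u'\in W',\ u''\in W'').\]
It follows that $|u'|+|u''|\leq2|u'+u''|$. So the sum $W:=W'+W''+\R\omega$ is direct, $\dim W\geq2^h+1$, and each $u=u'+u''+\tau\omega\in W$ satisfies
\[|u'|+|u''|+|\tau|\leq3|u|.\]
The set $\mathcal C$ contains the ball of radius $3^{-h}$ in each of the three summands. By convexity it contains the ball of radius $3^{-h-1}$ in $W$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}] For $h=\lceil\log_2d\rceil$ we have $2^h+1>d$, so the conclusion of Proposition \ref{prop:doubling} is impossible. Every admissible set therefore has fewer than
\[N_3:=2N_2^{\lceil\log_2d\rceil+1}\leq d^{C\log d}\]
points. If all distances in $Z$ are at least $T$, then $\frac4\pi Z$ is admissible. This proves the second statement.

For the first statement, let $X$ be any finite subset of $\frac4\pi Z$. A maximal $T$-separated subset of $X$ is admissible, so $X$ is covered by fewer than $N_3$ balls of radius $T$. The first positive zero of $J_\nu$ exceeds $\nu\geq1$ \cite[\S15.3]{watson}, so the points of $X$ are at mutual distance at least $1$. Comparing volumes, each of our balls contains at most $(2T+1)^d$ of them. Hence $\#X\leq N_3(2T+1)^d\leq d^{Cd}$, and the same bound holds for $\#Z$.
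\end{proof}

\appendix

\section{Background from linear algebra}

The following facts are standard, and we include the short proofs for convenience.

\begin{lemma}\label{lem:hadamard} The entrywise product of two matrices satisfies $\rank(S\circ D)\leq\rank S\cdot\rank D$.
\end{lemma}
\begin{proof} Write each matrix as a sum of matrices of rank one. The entrywise product of two such matrices has rank at most one.
\end{proof}

\begin{lemma}\label{lem:eigen} Let $A$ be a symmetric integer matrix. The product of its nonzero eigenvalues, counted with multiplicity, is a nonzero integer. If $\rank(A-S)\leq q$ for some matrix $S$, then at most $q$ eigenvalues of $A$ have absolute value greater than $\|S\|$.
\end{lemma}
\begin{proof} Up to sign, the product is the lowest nonzero coefficient of the characteristic polynomial. If $q+1$ orthogonal eigenvectors had eigenvalues of absolute value greater than $\|S\|$, their span would contain a nonzero $v\in\ker(A-S)$. This vector would satisfy both $|Av|>\|S\||v|$ and $Av=Sv$.
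\end{proof}

\begin{lemma}\label{lem:basis} Let $H\geq\sqrt d$, and let $e_1,\dots,e_q\in\R^d$ have length at most $H$. Suppose that each $e_h$ is at distance at least $1$ from the span of its predecessors. Then every $v$ in the span of $e_1,\dots,e_q$ satisfies
\[|v|\leq H^{2d-2}\Big(\sum_{h=1}^q(v\cdot e_h)^2\Big)^{1/2}.\]
\end{lemma}
\begin{proof} Consider the map $v\mapsto(v\cdot e_h)_h$ on the span. The product of its $q$ singular values is the volume of the parallelepiped spanned by the $e_h$, which is at least $1$. Each singular value is at most $\sqrt q\,H\leq H^2$, so the smallest is at least $H^{-2(q-1)}$.
\end{proof}

\begin{lemma}\label{lem:cramer} Any $\ell+1$ integer vectors with at most $\ell$ entries, all bounded in absolute value by $B\geq1$, satisfy a nontrivial linear relation with integer coefficients of absolute value at most $\ell!\,B^\ell$.
\end{lemma}
\begin{proof} Pass to a minimal dependent subfamily. By Cramer's rule it satisfies a nontrivial relation whose coefficients are, up to sign, minors of order at most $\ell$.
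\end{proof}

\end{document}
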